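\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[subsection]{Definition}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}\newcommand{\ZZ}{\mathbb Z}\newcommand{\NN}{\mathbb N}
\newcommand{\RR}{\mathbb R}\newcommand{\QQ}{\mathbb Q}\newcommand{\BA}{\mathbb A}
\newcommand{\fg}{\mathfrak g}\newcommand{\ft}{\mathfrak t}
\newcommand{\bC}{\mathbf C}\newcommand{\bX}{\mathbf X}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
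\newcommand{\cV}{\mathcal V}\newcommand{\cX}{\mathcal X}
\newcommand{\oM}{\overline{\mathcal M}{}}\newcommand{\oN}{\overline{\mathcal N}{}}
\newcommand{\sa}{\mathsf a}\newcommand{\sq}{\mathsf q}\newcommand{\sG}{\mathsf G}
\newcommand{\eps}{\varepsilon}\newcommand{\pa}{\partial}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\eu}{eu}\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\res}{res}\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Instanton counting and the Painlev\'e property]{Instanton counting and the Painlev\'e property: the Kyiv formula for arbitrary gauge group and matter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The AGT relation has a nonlinear consequence known as the Kyiv formula: for $SL(2)$ with fundamental matter, a Fourier transform of the Nekrasov partition function at $\eps_1=-\eps_2$ is the general tau function of a Painlev\'e equation. Its known extensions start from an isomonodromy problem, and no such problem is known for a general gauge theory.

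We prove that the phenomenon is general. Let $G$ be any semisimple simply connected group of rank $r$, and let $N$ be any representation with non-negative beta coefficients. Then the Fourier transform of the partition function of $(G,N)$ is the tau function of an algebraic symplectic differential system with $2r$-dimensional phase space. If the theory is asymptotically free, the partition function is entire and the system has the Painlev\'e property. The proof uses stable maps to the affine Grassmannian and a count of theta series.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The setup}
Let $G=G_1\times\dots\times G_s$ be a product of almost simple simply connected complex groups. Let $r$ be its rank, $T$ a maximal torus, $\ft\subset\fg$ the Lie algebras, $W$ the Weyl group and $\Lambda\subset\ft$ the coroot lattice. The letter $\alpha$ always denotes a root. The hyperplanes $\alpha(a)=j$, $j\in\ZZ$, in $\ft$ are called \emph{walls}.

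Let $(\cdot,\cdot)_i$ be the invariant form coming from $G_i$ for which the short coroots of $G_i$ have square length $2$, and let $(\cdot,\cdot)$ be the sum of these forms. Put $Q_i(a)=\frac12(a,a)_i$ and $Q=(Q_1,\dots,Q_s)$. For $d\in\NN^s$ we write $q^d=\prod q_i^{d_i}$ and $|d|=\sum d_i$. The Dynkin index $\iota(V)\in\NN^s$ of a representation $V$ is defined by $\tr_Va^2=2\,\iota(V)\cdot Q(a)$.

Fix a finite-dimensional representation $N=\bigoplus_{j\in J}N_j$ of $G$ and \emph{masses} $\mu\in\CC^J$. The letter $\chi$ runs over the non-zero weights of $N$, with multiplicity, and $\mu_\chi$ is the mass of the summand containing $\chi$. Set
$$\beta=\iota(\fg)-\iota(N)\in\ZZ^s.$$
We assume throughout that all $\beta_i\ge0$. The theory $(G,N)$ is \emph{asymptotically free} if all $\beta_i>0$.

\subsection{Instanton counting}
The moduli space $\Bun^d_G(\BA^2)$ of framed $G$-bundles with second Chern class $d$ carries a vector bundle $\cV_N$ of rank $\iota(N)\cdot d$. For $N=0$ the Nekrasov partition function \cite{N} is defined in \cite{B} and \cite[Section 6]{BFFR} by integrating $1$ over the Uhlenbeck space. The bundle $\cV_N$ has no evident extension to that space. We therefore regard framed bundles as based maps to the affine Grassmannian, as in \cite{B,BFG}, and use the corresponding space $\cM^d$ of stable maps. The bundle $\cV_N$ does extend to $\cM^d$, and we put
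\begin{equation}\label{E:Z}
Z=\sum_dq^dZ_d(a,\mu,\eps_1,\eps_2),\qquad Z_d=\int_{\cM^d}\eu_\mu(\cV_N).
\end{equation}
Here $a\in\ft$, and $\eu_\mu$ is the equivariant Euler class with the Chern roots of $\cV_{N_j}$ shifted by $\mu_j$. The details are in Section~\ref{S:maps}, and other definitions are discussed in Section~\ref{S:AGT}.

Unless $\eps_1,\eps_2$ are mentioned, we take $\eps_1=1$, $\eps_2=-1$. Let $\sG$ be the Barnes function, so that $\sG(1+x)=\Gamma(x)\sG(x)$, and put
$$\Pi(a)=\frac{\prod_\chi\sG(1+\chi(a)+\mu_\chi)}{\prod_\alpha\sG(1+\alpha(a))},\qquad\Phi=\Pi Z=\sum_dq^d\Phi_d.$$
The \emph{tau function}, or dual partition function of \cite{NO}, and the \emph{Hamiltonians} are
\begin{equation}\label{E:tau}
\tau=\sum_{\nu\in\Lambda}e^{(\eta,\nu)}q^{Q(a+\nu)}\Phi(a+\nu),\qquad H_i=\pa_i\log\tau,
\end{equation}
where $\eta\in\ft$, and $\pa_i=q_i\,\pa/\pa q_i$ is taken with $a$ and $\eta$ fixed.

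To make sense of this formally, put $y^\nu=e^{(\eta,\nu)}\prod_iq_i^{(a,\nu)_i}$. Then
$$\tau=q^{Q(a)}\Theta,\qquad\Theta=\sum_\nu y^\nu q^{Q(\nu)}\Phi(a+\nu)\in\cO[\Lambda][[q]],$$
where $\cO$ is the field of meromorphic functions on $\ft$. Let $\cL$ be the fraction field of this ring. It carries the derivations $\pa_i$, and the Poisson bracket for which $(a,\eta)$ are Darboux coordinates:
\begin{equation}\label{E:ops}
\begin{aligned}
\pa_i(fy^\nu q^d)&=\bigl(d_i+(a,\nu)_i\bigr)fy^\nu q^d,\\
\{fy^\nu,gy^\lambda\}&=(g\nabla_\lambda f-f\nabla_\nu g)\,y^{\nu+\lambda}.
\end{aligned}
\end{equation}
Here $f,g\in\cO$, the $q_i$ are central, and $\nabla_\nu$ is the directional derivative on $\ft$. The $\pa_i$ commute and preserve the bracket, and $H_i=Q_i+\pa_i\Theta/\Theta\in\cL$.

\subsection{The main results}
Let $B$ be the ring of formal power series over $\CC$ in those $q_i$ for which $\beta_i=0$, and let $K$ be the fraction field of $B[q_1,\dots,q_s]$. In the asymptotically free case $K=\CC(q)$. In all cases the elements of $K$ are independent of $a$ and $\eta$. Let $\cH\subset\cL$ be the field generated over $K$ by the $H_i$ and all their derivatives with respect to $\pa_1,\dots,\pa_s$.

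\begin{Thm}\label{T:alg}
\begin{enumerate}
\item The field $\cH$ is finitely generated of transcendence degree $2r$ over $K$. A transcendence basis has non-zero Jacobian with respect to $(a,\eta)$.
\item There is a finite extension $\cP\subset\cL$ of $\cH$ which is closed under the $\pa_i$ and the Poisson bracket. The bracket is non-degenerate on $\cP$ over $K$.
\item One can choose $\cP$ to contain the Hamiltonians for all masses in $\mu+\ZZ^J$.
\end{enumerate}
\end{Thm}

Thus the $H_i$ satisfy an algebraic differential system, for which $(a,\eta)$ is a full set of constants of integration. Part (2) gives an invariant algebraic symplectic form, and part (3) gives B\"acklund transformations.

\begin{Thm}\label{T:an}
Assume that $(G,N)$ is asymptotically free.
\begin{enumerate}
\item If $a$ lies on no wall, then $Z$ is an entire function of $q$, and the series $\tau$ converges absolutely for all $\eta$ and all $\log q\in\CC^s$.
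\item Let $\cX$ be a smooth affine variety with function field $\cH$, on which the functions $q_i^{\pm1},H_i$ and the vector fields $\pa_i$ are regular. Along the integral manifold through any point of $\cX$, the $H_i$ are the logarithmic derivatives of an entire function of $\log q$.
\end{enumerate}
\end{Thm}

\begin{Cor}\label{C:simple}
Let $G$ be almost simple. There is an irreducible polynomial $P\in K[h_0,\dots,h_{2r}]$ such that $H=q\frac d{dq}\log\tau$ satisfies
\begin{equation}\label{E:ode}
P(H,\pa H,\dots,\pa^{2r}H)=0,\qquad\pa=q\frac d{dq},
\end{equation}
and $H$ satisfies no equation of lower order over $K$. If $\beta>0$, then $P$ is polynomial in $q$, and every solution of \eqref{E:ode} along which $\pa P/\pa h_{2r}$ is not identically zero is meromorphic on the universal cover of $\CC^*$.
\end{Cor}

For example, $E_7$ with two copies of its $56$-dimensional representation gives an equation of order $14$ with the Painlev\'e property, whose general solution is \eqref{E:tau}.

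We do not obtain $P$ in closed form, nor a Lax pair for it. In the couplings with $\beta_i=0$ our results are formal. We treat only full hypermultiplets, that is, matter of the form $N\oplus N^*$.

\subsection{Earlier work}
Differential equations for partition functions have usually come from representation theory. In \cite{B} the partition function with a Borel reduction is identified with a Whittaker matrix coefficient, and so satisfies the quantum Toda equations. Braverman, Feigin, Finkelberg and Rybnikov \cite{BFFR} extended this picture to finite $W$-algebras and explained its relation to the AGT conjecture \cite{AGT}. For pure simply laced theories that conjecture was proved in \cite{SV,MO,BFN}.

Gamayun, Iorgov and Lisovyy \cite{GIL1,GIL2} discovered that for $SL(2)$ with fundamental matter the series \eqref{E:tau} solves Painlev\'e VI, V and III. Proofs and extensions to other theories of type $A$ are given in \cite{ILT,BS,GL,BDGT,JN}. For $N=0$ and general $G$, explicit equations of Toda type were proposed and tested in \cite{BGT}. In all these works the equation is known in advance. We are not aware of any earlier result for general $(G,N)$. For unitary groups, convergence of $Z$ has been studied through sums over partitions; see \cite{ABT,LF}.

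\subsection{The method}
The logarithmic derivatives of a classical theta function satisfy algebraic equations because there are few theta functions of given level. We imitate this argument. A residue formula for $Z$ shows that the poles of $\tau$ cancel on a blow-up of the $(a,\eta)$-space. The regularity of $\eps_1\eps_2\log Z$ and the inequalities $\beta_i\ge0$ control the growth in $a$. A theta series of level $k$ has $k^r$ components, and its leading term is then given by polynomials of degree $O(k)$ in $r$ variables. This accounts for the number $2r$. The resulting equations give convergence when $\operatorname{Im}a$ is large, and the maximum principle extends it to all $a$.

Several ingredients are borrowed. The residue formula is Givental's recursion \cite{Gi1} for the affine Grassmannian. For $SL(2)$ it amounts to Zamolodchikov's recursion \cite{Za}, and for $SL(n)$ with fundamental or adjoint matter it is proved in \cite{SB}. Formula \eqref{E:cone} below is in the spirit of \cite{Gi2}, and the use of two fixed points to bound a pole follows \cite{Gi1,BE}. The cancellation of poles is modelled on the residue conditions of \cite{GKV} and the blow-up of \cite{BFM}. Isomonodromic tau functions are treated as generalized theta series in \cite{CLT}.

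\subsection{Organization of the paper}
In Section~\ref{S:maps} we define $Z$ and prove three properties of it. No other geometric input is used. Section~\ref{S:theta} treats the cancellation of poles, and Section~\ref{S:count} the count of theta series. Theorem~\ref{T:alg} is proved in Section~\ref{S:coord} and Theorem~\ref{T:an} in Section~\ref{S:conv}. Section~\ref{S:AGT} compares our partition function with those in the AGT conjecture.

\section{Stable maps and the partition function}\label{S:maps}

\subsection{Based bundles}
Fix two projective lines $\bC$ and $\bX$. A \emph{tree} is a connected nodal projective curve $\Sigma$ of arithmetic genus $0$ with a smooth marked point $o$. A \emph{based bundle} is a $G$-bundle $\cF$ on $\Sigma\times\bX$, trivialized along $o\times\bX$, which is trivial on $\Sigma\times x$ for generic $x\in\bX$.

Let $p$ be the projection to $\bX$ and let $V$ be a representation of $G$. Then $p_*V_\cF(-o)=0$, and $R^1p_*V_\cF(-o)$ is a torsion sheaf. Hence the only cohomology of $V_\cF(-o)$ is
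$$\cV_V=H^1(\Sigma\times\bX,V_\cF(-o)).$$
By Riemann--Roch its dimension is $\iota(V)\cdot d$, where $d\in\NN^s$ is the second Chern class of $\cF$.

Let $\oN^d$ be the stack of triples $(\Sigma,o,\cF)$ such that every component of $\Sigma$ of second Chern class $0$ has at least three special points. Let $\oM^d$ be the stack of triples together with a map $\Sigma\to\bC$ of degree one which sends $o$ to $\infty$ and is an isomorphism over a neighbourhood of $\infty$. In this case stability is required only of the components contracted in $\bC$. Let $\cN^d\subset\oN^d$ and $\cM^d\subset\oM^d$ be the open substacks where $\cF$ is trivial on $\Sigma\times\infty$. The locus $\Sigma=\bC$ in $\cM^d$ is $\Bun_G^d(\BA^2)$.

\begin{Lem}\label{L:stack}
The stacks $\oN^d$ and $\oM^d$ are smooth separated Deligne--Mumford stacks of finite type, and $\oN^d$ is proper. The locus $\Sigma=\bC$ is dense in $\oM^d$, and $\dim\oM^d=\iota(\fg)\cdot d$. Each $\cV_V$ is a vector bundle.
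\end{Lem}

\begin{proof}
Fix a faithful self-dual representation $V$ and put $b=\iota(V)\cdot d$. For a family of based bundles, $Rp_*V_\cF(-o)$ is locally a map between two vector bundles of equal rank, generically invertible on each fibre. Its determinant defines a relative divisor $D$ of degree $b$ on $\bX$.

Off $D$, restriction to $o$ identifies $p_*V_\cF$ with the constant bundle $V$. The resulting map $V\otimes\cO_\Sigma\to V_\cF$ is an isomorphism, since its determinant is constant on $\Sigma$. As $SL(V)/G$ is affine, this trivializes $\cF$ off $D$. The equation of $D$ annihilates $R^1p_*V_\cF(-o)$. Together with self-duality this gives
\begin{equation}\label{E:bound}
V(-D)\subset V_\cF\subset V(D).
\end{equation}
Let $\Gr^b\to\bX^{(b)}$ be the closed subscheme of the Beilinson--Drinfeld Grassmannian defined by \eqref{E:bound}; it is projective. Then $\cF$ is a map from $\Sigma$ to the fibre of $\Gr^b$ over $D$. By the Pl\"ucker embedding, it contracts exactly the components of second Chern class $0$.

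So $\oN^d$ is the closed substack of Kontsevich's stack of one-pointed stable maps to the fibres of $\Gr^b$ given by two conditions: $o$ goes to the unit section, and the divisor of the associated bundle is the given point of $\bX^{(b)}$. In the same way $\oM^d$ is locally closed in the stack of stable maps to the fibres of $\bC\times\Gr^b$.

Since $H^2(\fg_\cF(-o))=0$, both stacks are smooth over the smooth stacks of the underlying curves. This gives smoothness, density and the dimension. The last assertion follows from the vanishing of $H^0$ and $H^2$.
\end{proof}

\subsection{Equivariant integration}
The torus $T\times\CC^*\times\CC^*$ acts by changing the trivialization and by rotating $\bC$ and $\bX$, with tangent weights $\eps_1$ and $\eps_2$ at $0$. A point of $\oM^d$, $d\ne0$, is fixed by the rotation of $\bC$ exactly when it consists of the trivial bundle over $\bC$ with a point of $\oN^d$ attached at $0$. Hence the fixed loci of the whole torus in $\oM^d$ and $\cM^d$ are proper, and \eqref{E:Z} is defined by the localization formula \cite{GP}. If $\psi$ is the class of the cotangent line at $o$, then
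\begin{equation}\label{E:J}
Z_d=\int_{\cN^d}\frac{\eu_\mu(\cV_N)}{\eps_1(\eps_1-\psi)},\qquad d\ne0.
\end{equation}
The same relation holds between integrals over $\oM^d$ and $\oN^d$.

For a triple $\kappa=(\alpha,m,n)$ with $m,n\ge1$ put
\begin{gather*}
p_\kappa=m\eps_1+n\eps_2-\alpha(a),\qquad\hat a=a-n\eps_2\alpha^\vee,\\
V_\kappa=\frac{\ch_V(a)-\ch_V(\hat a)}{(1-e^{-\eps_1})(1-e^{-\eps_2})}\bigg|_{p_\kappa=0}.
\end{gather*}
We shall see that $V_\kappa$ is a finite sum of exponentials, and that the term $1$ occurs in $\fg_\kappa$ exactly once. For such sums we write $\eu(\sum e^w)=\prod w$.

\begin{Prop}\label{P:Z}
The series $Z$ has constant term $1$ and the following properties.
\begin{enumerate}
\item[(Z1)] $Z_d$ is $W$-invariant and homogeneous of degree $-\beta\cdot d$ in $(a,\mu,\eps_1,\eps_2)$. Its product with $\prod_{mn\le|d|}p_\kappa$ is a polynomial in $a,\mu,\eps_1^{\pm1},\eps_2^{\pm1}$.
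\item[(Z2)] The coefficients of $\eps_1\eps_2\log Z$ have no poles along $\eps_1=0$ or $\eps_2=0$.
\item[(Z3)] On the hyperplane $p_\kappa=0$ we have
$$p_\kappa Z(a)=q^{mnQ(\alpha^\vee)}\,\frac{\eu_\mu(N_\kappa)}{\eu(\fg_\kappa-1)}\,Z(\hat a).$$
\end{enumerate}
\end{Prop}

\begin{proof}
Invariance and homogeneity follow from the action of $G$ and Lemma~\ref{L:stack}.

\emph{Step 1: the fixed points.} A fixed point of $\cN^d$ has divisor $b\cdot0$, so it is a stable map to the affine Grassmannian. Its non-contracted components, called edges, are covers of closures of one-dimensional torus orbits, totally ramified over the two fixed points. The invariant curves through the unit are $c\mapsto\exp(cz^{-n}e_{-\alpha})$ with $n\ge1$, where $z$ is the coordinate on $\bX$. Call an $m$-fold cover of such a curve an edge of type $\kappa=(\alpha,m,n)$. Its tangent weights at the unit and at the far end are $w_\kappa$ and $-w_\kappa$, where
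$$w_\kappa=(n\eps_2-\alpha(a))/m,\qquad p_\kappa=m(\eps_1+w_\kappa).$$
Over the far end, the bundle on $\BA^1\subset\bX$ is equivariantly trivial with $a$ replaced by $\hat a$. (For $SL(2)$, the lattice spanned by $v_++cz^{-n}v_-$ and $v_-$ tends to the one spanned by $z^nv_+$ and $z^{-n}v_-$.)

Localization on the product of the edge with $\BA^1$ shows that $\cV_V$, for the edge alone, has character $V_\kappa$ with $\eps_1=-w_\kappa$. Its rank is $\iota(V)\cdot(Q(a)-Q(\hat a))/\eps_1\eps_2$, so the edge has class $mnQ(\alpha^\vee)$. The roots $\pm\alpha$ contribute $\sum e^{i\eps_1+j\eps_2}$ to $\fg_\kappa$, summed over $-m<i\le m$, $-n<j\le n$. The other roots contribute no zero weight. The single zero weight cancels against the automorphisms of the two-pointed edge.

Cut a tree at a node $o'$ into $\Sigma'\ni o$ and $\Sigma''$. The exact sequence
$$0\to\cO_{\Sigma''}(-o')\to\cO_\Sigma(-o)\to\cO_{\Sigma'}(-o)\to0$$
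shows that $\cV_V$ is additive under cutting. In $K$-theory the tangent space of $\cN^d$ is $\cV_\fg$, plus the deformations of $(\Sigma,o)$, minus its automorphisms.

Let $E_\kappa$ be the contribution to $\sum q^d\int_{\cN^d}\eu_\mu(\cV_N)$ of the fixed loci in which $o$ lies on an edge of type $\kappa$. It does not involve $\eps_1$. At the far end of this edge there is either nothing, or an arbitrary fixed point of some $\cN^{d'}$ with parameter $\hat a$. The first case contributes the automorphism factor $-w_\kappa$. The second contributes the node factor $(-w_\kappa-\psi)^{-1}$. The deck group has order $m$. So \eqref{E:J} gives
\begin{equation}\label{E:edge}
E_\kappa=-\frac{w_\kappa}m\,q^{mnQ(\alpha^\vee)}\,\frac{\eu_\mu(N_\kappa)}{\eu(\fg_\kappa-1)}\,Z(\hat a)\Big|_{\eps_1=-w_\kappa}.
\end{equation}
The substitution is legitimate because $p_\kappa=m\eps_1-n\eps_2-\alpha(\hat a)$ is not proportional to any $p_{\kappa'}(\hat a)$.

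In the remaining fixed loci, $o$ lies on a contracted subtree from which $k\ge2$ edges emerge. Recall that
$$\int_{\overline M_{0,k+1}}\prod_{i=0}^k\frac1{w_i-\psi_i}=\frac1{w_0\cdots w_k}\Bigl(\sum_i\frac1{w_i}\Bigr)^{k-2}.$$
With $x=1/\eps_1$ and $x_\kappa=1/w_\kappa$ we obtain
\begin{equation}\label{E:tree}
Z=\sum_{k\ge0}\frac1{k!}\sum_{\kappa_1,\dots,\kappa_k}x^2(x+x_{\kappa_1}+\dots+x_{\kappa_k})^{k-2}\prod_ix_{\kappa_i}E_{\kappa_i}.
\end{equation}
The terms $k=0,1$ are $1$ and $\sum_\kappa E_\kappa/\eps_1(\eps_1+w_\kappa)$, as they should be.

\emph{Step 2: the poles in $\eps_1$.} The terms of \eqref{E:tree} with $k\ne1$ are polynomials in $1/\eps_1$. So, as a function of $\eps_1$, the coefficient $Z_d$ has a pole at $0$ and otherwise at most simple poles at the points $-w_\kappa$ with $mn\le|d|$. Formula \eqref{E:edge} now gives (Z3).

Put $\varphi(v)=\sum x_\kappa E_\kappa e^{x_\kappa v}$ and let $u(v)$ be the solution of $u=v+\varphi(u)$. Let $Z(v)$ be obtained by multiplying each term of \eqref{E:tree} by $\exp((x+\sum x_{\kappa_i})v)$. Lagrange inversion gives $Z'(v)=xe^{xu(v)}$. Integrate, using $dv=(1-\varphi'(u))du$. No constant appears, since every term carries the factor $e^{xv}$. At $v=0$ we get
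\begin{equation}\label{E:cone}
Z=e^{u/\eps_1}\Bigl(1-\sum_\kappa\frac{x_\kappa E_\kappa e^{x_\kappa u}}{\eps_1+w_\kappa}\Bigr),\qquad u=u(0).
\end{equation}
As $u$ does not involve $\eps_1$, the series $\eps_1\log Z$ is regular along $\eps_1=0$.

\emph{Step 3: the poles in $\eps_2$.} Let $\overline Z$ be defined like $Z$, with $\oM^d$ in place of $\cM^d$. Let $\overline Z{}'$ be the same series with the hyperplane class $\{D\ni0\}$ of $\bX^{(b)}$ inserted. This class restricts to $b'\eps_2$ at the fixed divisor $b'\cdot0+b''\cdot\infty$. We claim that
\begin{equation}\label{E:double}
\overline Z=Z(\eps_2)\,Z(-\eps_2),\qquad\overline Z{}'=\eps_2\,(\mathcal DZ)(\eps_2)\,Z(-\eps_2),
\end{equation}
where $\mathcal D$ multiplies $q^d$ by $b=\iota(V)\cdot d$.

Indeed, let $U\subset\bX^{(b')}\times\bX^{(b'')}$ consist of the disjoint pairs $(D',D'')$ with $\infty\notin D'$ and $0\notin D''$. This is an equivariant \'etale neighbourhood of the fixed divisor, with a single fixed point. So the contribution of that divisor may be computed on $\oM^d\times_{\bX^{(b)}}U$. Over $U$ we have $\Gr^b=\Gr^{b'}\times\Gr^{b''}$. Projection and stabilization give a map
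$$\oM^d\times_{\bX^{(b)}}U\longrightarrow\bigsqcup_{d'+d''=d}(\cM^{d'}\times\cM^{d''})|_U,$$
where the second factor is taken in the chart at $\infty\in\bX$. This map is proper. To see it, allow bubbles over $\infty\in\bC$; the map then goes between proper stacks over $U$, and such a bubble survives in at least one factor. The map is an isomorphism over the dense locus of smooth curves, and $\cV_N$ is the pull-back of $\cV_N\boxplus\cV_N$. The projection formula gives \eqref{E:double}.

Since $\oN^d$ is proper, \eqref{E:J} shows that the coefficients of $\overline Z$ and $\overline Z{}'$ lie in $\QQ[a,\mu,\eps_2][[\eps_1^{-1}]]$. The same then holds for $\overline Z{}'/\overline Z=\eps_2\mathcal D\log Z$, and hence for $\eps_2\log Z$. By Step 2, the product of $Z_d$ with $\prod_{mn\le|d|}p_\kappa$ and a power of $\eps_1$ is a polynomial in $\eps_1$. Its coefficients therefore lie in $\QQ[a,\mu,\eps_2^{\pm1}]$, which is (Z1). The same argument for the coefficients of $\eps_2\log Z$, with higher powers of the $p_\kappa$, completes the proof of (Z2).
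\end{proof}

\section{The tau function as a theta series}\label{S:theta}

\subsection{The one-loop factor}
For $(\eps_1,\eps_2)$ near $(1,-1)$ let $\gamma(x)=\Gamma_2(x+\eps_1|\eps_1,-\eps_2)$ be Barnes' double gamma function. The function $1/\gamma$ is holomorphic in $(x,\eps_1,\eps_2)$. Its divisor is the sum of the hyperplanes $x=-i\eps_1+j\eps_2$ with $i\ge1$, $j\ge0$, and
\begin{equation}\label{E:gamma}
\frac{\gamma(x)\,\gamma(x-\eps_1-\eps_2)}{\gamma(x-\eps_1)\,\gamma(x-\eps_2)}=x.
\end{equation}
At $(1,-1)$ the function $\gamma$ is a constant multiple of $(2\pi)^{x/2}/\sG(1+x)$. The weights of a representation add up to zero. So, up to a constant factor, we may extend $\Pi$ and $\Phi=\Pi Z$ to nearby $(\eps_1,\eps_2)$ by
$$\Pi(a)=\prod_\alpha\gamma(\alpha(a))\Big/\prod_\chi\gamma(\chi(a)+\mu_\chi).$$

Fix a root $\alpha$ and put $c=Q(\alpha^\vee)\in\NN^s$. Write $a_\perp$ for the projection of $a$ to $\ker\alpha$ along $\alpha^\vee$.

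\begin{Lem}\label{L:cancel}
Let $a_\perp$ be generic and write $\Phi(x)=\Phi(a_\perp+x\alpha^\vee/2)$. For $\eps_1=-\eps_2=1$, any $\delta\in\{0,1\}$ and any $p\ge0$, all coefficients of the series
$$\sum_{l\in\delta+2\ZZ}q^{cl^2/4}\,(xl)^p\,\Phi(x+l)$$
are regular at $x=0$.
\end{Lem}

\begin{proof}
Take first $\eps_1,\eps_2$ generic. The poles of $\Phi(x)$ coming from $\pm\alpha$ are simple, and lie at $x=m\eps_1+n\eps_2$ with $m\neq0$. They come from $Z$ if $mn>0$ and from $\Pi$ otherwise. Denote the residues by $\res_{m,n}$, so that $\res_{0,n}=0$.

Let $m,n\ge1$ and $p_\kappa=0$. Applying \eqref{E:gamma} to the characters $N_\kappa$ and $e^u\fg_\kappa$ gives
\begin{align*}
\eu_\mu(N_\kappa)&=\prod_\chi\frac{\gamma(\chi(a)+\mu_\chi)}{\gamma(\chi(\hat a)+\mu_\chi)},\\
u\,\eu(\fg_\kappa-1)+O(u^2)&=\prod_{\alpha'}\frac{\gamma(\alpha'(a)+u)}{\gamma(\alpha'(\hat a)+u)},
\end{align*}
the second product being over all roots. Its only singular factor at $u=0$ is $\gamma(-\alpha(\hat a)+u)$. The residue of that factor is minus the residue of $\gamma(-x)$ at $x=\alpha(\hat a)=m\eps_1-n\eps_2$. Hence
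$$\Pi(a)\,\frac{\eu_\mu(N_\kappa)}{\eu(\fg_\kappa-1)}=-\operatorname*{Res}_{x=m\eps_1-n\eps_2}\Pi.$$
Since $p_\kappa=m\eps_1+n\eps_2-x$, property (Z3) becomes $\res_{m,n}=q^{mnc}\res_{m,-n}$. As $\Phi$ is even in $x$, we also have $\res_{-m,-n}=-\res_{m,n}$. Therefore
\begin{equation}\label{E:res}
\res_{m,n}=-q^{mnc}\res_{-m,n}\qquad\text{for all }m,n\in\ZZ.
\end{equation}

Put $\eps=\eps_1+\eps_2$ and consider
$$\sum_{l\in\delta+2\ZZ}q^{cl^2/4}\,(xl+\eps l^2/2)^p\,\Phi(x+l\eps_1).$$
Each coefficient is a finite sum, meromorphic near $(x,\eps_1,\eps_2)=(0,1,-1)$. There it has at most simple poles, along the hyperplanes $x=n\eps$. The residue of the $l$-th term along $x=n\eps$ is
$$q^{cl^2/4}\,\bigl(\eps l(2n+l)/2\bigr)^p\,\res_{n+l,n}.$$
By \eqref{E:res} it changes sign under $l\mapsto-2n-l$. So the sum is holomorphic, and we may put $\eps_1=-\eps_2=1$.
\end{proof}

\subsection{Theta series}
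Let $\cR\subset\cL$ be the ring of series $S=\sum S_\nu y^\nu=\sum S_{\nu,d}\,y^\nu q^d$, with $S_{\nu,d}\in\cO$ and $d\in\ZZ^s$, whose non-zero terms satisfy $d_i\ge Q_i(\nu)/C-C$ for all $i$ and some $C>0$. The group $W$ acts on $a$ and $\nu$. An element $\lambda\in\Lambda$ acts by
$$\sigma_\lambda:\quad a\mapsto a+\lambda,\qquad y^\nu\mapsto y^\nu\prod_iq_i^{(\nu,\lambda)_i}.$$
These automorphisms of $\cR$ commute with the $\pa_i$ and preserve the bracket. We have $\sigma_\lambda\Theta=(y^\lambda q^{Q(\lambda)})^{-1}\Theta$, and it follows that the $H_i$ are invariant.

\begin{Def}\label{D:theta}
A \emph{theta series of level $k$} is a $W$-invariant element $S\in\cR$ such that $\sigma_\lambda S=(y^\lambda q^{Q(\lambda)})^{-k}S$ for all $\lambda$. It is \emph{regular} if for every wall $x=\alpha(a)-j=0$, every $\nu\in\Lambda$ and every $p\ge0$, the coefficients of
\begin{equation}\label{E:reg}
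\sum_{l\in\ZZ}q^{jlc}\,(xl)^p\,S_{\nu+l\alpha^\vee},\qquad c=Q(\alpha^\vee),
\end{equation}
have no pole along that wall.
\end{Def}

\begin{Lem}\label{L:theta}
The series $\Theta$ and $H_i\Theta$ are regular of level $1$. Products of regular theta series are regular. If $f\Theta^k$ and $g\Theta^{k'}$ are regular of levels $k$ and $k'$, then $(\pa_if)\Theta^{k+1}$ and $\{f,g\}\Theta^{k+k'+1}$ are regular of levels $k+1$ and $k+k'+1$.
\end{Lem}

\begin{proof}
For $S=\Theta$ put $l'=j+\alpha(\nu)+2l$. Then $\alpha(a+\nu+l\alpha^\vee)=x+l'$, and $jlc+Q(\nu+l\alpha^\vee)$ differs from $cl'^2/4$ by a constant. So $\Theta$ is regular by Lemma~\ref{L:cancel}.

All the other elements lie in $\cR$, and they are theta series because $H_i$, $f$ and $g$ are invariant. To check regularity, make the substitution
$$y^\nu\mapsto y^{\nu_\perp}\bigl(q^{jc}e^{xu}\bigr)^{\alpha(\nu)/2}$$
and expand in powers of $u$. This is a ring homomorphism $S\mapsto S(x)$. Condition \eqref{E:reg} says exactly that $S(x)$ has no pole at $x=0$. This settles products.

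In the new variables $\pa_i$ becomes $q_i\,\pa/\pa q_i+c_i\,\pa/\pa u$, plus an operator in $a_\perp,y^{\nu_\perp}$. So it creates no poles. The bracket becomes $2x^{-1}\,\pa/\pa x\wedge\pa/\pa u$, plus a bracket in $a_\perp,y^{\nu_\perp}$. So it creates at most a simple pole. But a theta series of level $k$ satisfies $S(-x)=e^{kjxu}S(x)$, by its behaviour under the reflection in the wall. Hence it cannot have a pole of order exactly one.
\end{proof}

\section{Counting theta series}\label{S:count}

\subsection{The growth filtration}
Let $\cO'$ be the ring of rational functions on $\ft$ with poles only on walls. The degree of a rational function is the degree of its numerator minus that of its denominator. Put $F=\log Z=\sum q^dF_d$. By (Z1) and (Z2), $\eps_1\eps_2F_d$ is homogeneous of degree $2-\beta\cdot d$, and its denominator is a product of forms $p_\kappa$. These forms still have degree $1$ at $\eps_1=-\eps_2=1$. Therefore
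\begin{equation}\label{E:deg}
F_d\in\cO'[\mu],\qquad\deg F_d\le2-\beta\cdot d,
\end{equation}
where the degree may be taken jointly in $(a,\mu)$.

For $k\in\ZZ$ we have $\sG(1+x+k)=\sG(1+x)\Gamma(1+x)^kg_k(x)$, where $g_k$ is a product of $k(k-1)/2$ factors $x+j$, $j\in\ZZ$. Hence $\Pi(a+\nu)=\Pi(a)\Gamma_\nu(a)\ell_\nu(a)$, with
$$\Gamma_\nu=\frac{\prod_\chi\Gamma(1+\chi(a)+\mu_\chi)^{\chi(\nu)}}{\prod_\alpha\Gamma(1+\alpha(a))^{\alpha(\nu)}},\qquad
\ell_\nu=\frac{\prod_\chi g_{\chi(\nu)}(\chi(a)+\mu_\chi)}{\prod_\alpha g_{\alpha(\nu)}(\alpha(a))}.$$
The function $\ell_\nu$ lies in $\cO'$ and has degree $-\beta\cdot Q(\nu)$. We use two further normalizations of the variables $y$:
$$\hat y^\nu=\Gamma_\nu\,y^\nu,\qquad\tilde y^\nu=e^{\nabla_\nu F}\,\hat y^\nu.$$
Both changes shift $\log y$ by a closed $1$-form in $a$, so the formula for the bracket is unchanged. The formula for $\pa_i$ is unchanged in the variables $\hat y$. We have
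\begin{align}
\Theta/\Pi&=\sum_\nu\hat y^\nu q^{Q(\nu)}\ell_\nu(a)\,Z(a+\nu),\label{E:hat}\\
\theta:=\Theta/\Phi&=\sum_\nu\tilde y^\nu q^{Q(\nu)}\ell_\nu(a)\exp\bigl(F(a+\nu)-F(a)-\nabla_\nu F(a)\bigr).\label{E:tilde}
\end{align}
Let $\cG_k$ be the space of series $\sum t_{\nu,d}\,\tilde y^\nu q^d\in\cO'[\Lambda][[q]]$ with $\deg t_{\nu,d}\le k-\beta\cdot d$.

\begin{Lem}\label{L:growth}
\begin{enumerate}
\item We have $\cG_k\cG_{k'}\subset\cG_{k+k'}$, $\pa_i\cG_k\subset\cG_{k+1}$ and $\{\cG_k,\cG_{k'}\}\subset\cG_{k+k'-1}$.
\item The series $\theta^{\pm1}$ and $\log\theta$ lie in $\cG_0$. The series $H_i$ and $\pa_iH_i$ lie in $\cG_2$.
\item For $\mu'\in\ZZ^J$ let $\Theta_\pm,H_i^\pm$ correspond to the masses $\mu\pm\mu'$. There is $k(\mu')\ge2$, independent of $\mu$, such that $\cG_{k(\mu')}$ contains
\begin{equation}\label{E:back}
\Theta_+\Theta_-/\Theta^2\qquad\text{and}\qquad H_i^+\,\Theta_+\Theta_-/\Theta^2.
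\end{equation}
\end{enumerate}
\end{Lem}

\begin{proof}
By \eqref{E:deg}, $\pa_i\log\tilde y^\nu=(a,\nu)_i+\pa_i\nabla_\nu F$ lies in $\cG_1$. This gives (1).

The exponent in \eqref{E:tilde} is a Taylor remainder of second order, so it lies in $\cG_0$. Also $\theta\equiv1$ modulo $q$. Finally $H_i=Q_i+\pa_iF+\pa_i\log\theta$, and $\pa_i$ does not raise the degree of a series independent of $y$. This gives (2).

For (3), expand $\Theta_+\Theta_-/\Phi^2$ as in \eqref{E:tilde}, as a sum over pairs $\nu,\nu'$. The extra gamma factors of $\Theta_+$ and $\Theta_-$ cancel. In $\ell_\nu\ell_{\nu'}$ the indices $\chi(\nu),\chi(\nu')$ are shifted by $\pm\mu'_\chi$. This changes the degree by a constant, because the weights of each $N_j$ add up to zero. The exponent is
$$F(a+\nu,\mu+\mu')+F(a+\nu',\mu-\mu')-2F(a,\mu)-\nabla_{\nu+\nu'}F(a,\mu),$$
which is again a remainder of second order. Inserting $H_i^+$ multiplies each term by $(Q_i+\pa_iF)(a+\nu,\mu+\mu')\in\cG_2$.
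\end{proof}

\subsection{The algebra $\cA$}
Let $\cA_k\subset\cL$, $k\ge1$, be the smallest family of $B$-modules with the following two properties. First, $1\in\cA_1$, $H_i\in\cA_2$, $q_i\in\cA_{\beta_i}$ if $\beta_i>0$, and the elements \eqref{E:back} lie in $\cA_{k(\mu')}$. Second,
$$\cA_k\cA_{k'}\subset\cA_{k+k'},\qquad\pa_i\cA_k\subset\cA_{k+1},\qquad\{\cA_k,\cA_{k'}\}\subset\cA_{k+k'+1}.$$
Put $\cA=\bigcup\cA_k$. By Lemmas~\ref{L:theta} and~\ref{L:growth}, every $f\in\cA_k$ lies in $\cG_k$, and $f\Theta^k$ is a regular theta series of level $k$. Let $s'$ be the number of $i$ with $\beta_i>0$.

\begin{Prop}\label{P:rank}
The rank of $\cA_k$ over $B$ is $O(k^{2r+s'})$, uniformly in $\mu$.
\end{Prop}

\begin{proof}
The module $\cA_k$ is spanned by the expressions built from the listed elements by the listed operations. In the variables $\hat y$ their coefficients lie in $\cO'[\mu]$, by \eqref{E:hat}. Expand them in a basis of $\cO'$. A bound on the rank then means the vanishing of minors, whose coefficients are polynomials in $\mu$. So we may assume that no $\mu_j$ is rational.

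Choose a set $\Lambda_k$ of representatives of $\Lambda/k\Lambda$ with $|\alpha(\nu)|\le Ck$ for all $\alpha$ and all $\nu\in\Lambda_k$. Here $C$ is an integer depending only on $G$. Put
$$\Delta=\prod_\alpha\prod_{0\le j\le C}(\alpha(a)-j)^{2Ck}.$$
Choose a $\CC$-linear projection $\operatorname{pr}:\cO'\to\CC[\ft]$ which does not raise degrees; in particular it kills functions of negative degree. For $f\in\cA_k$ write $f\theta^k=\sum t_{\nu,d}\,\tilde y^\nu q^d\in\cG_k$, and set
$$\pi(f)=\Bigl(\sum_d\operatorname{pr}(\Delta\,t_{\nu,d})\,q^d\Bigr)_{\nu\in\Lambda_k}.$$
The polynomial $\operatorname{pr}(\Delta t_{\nu,d})$ has degree at most $k+\deg\Delta-\beta\cdot d$, and $\deg\Delta=O(k)$. So $\pi$ is a $B$-linear map to a free module of rank $O(k^r\cdot k^r\cdot k^{s'})$. It remains to show that $\pi$ is injective.

Let $f\ne0$ and $S=f\Theta^k$. Define the \emph{energy} of a non-zero coefficient $S_{\nu,d}$ to be $|d|-|Q(\nu)|/k$. The transformation law under $\sigma_\lambda$ identifies $S_{\nu,d}(a+\lambda)$ with a coefficient of $y^{\nu+k\lambda}$ of the same energy. Hence the minimal energy is attained, and it is attained at some $(\nu,d)$ with $\nu\in\Lambda_k$. For this pair
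$$S_{\nu,d}=\Pi^k\,\Gamma_\nu\,t_{\nu,d}\ne0.$$
We shall show that $\Delta t_{\nu,d}$ is a polynomial, so that $\pi(f)\ne0$.

Consider a wall $x=\alpha(a)-j=0$ with $j\ge0$, and put $b=kj+\alpha(\nu)$. The coefficient of $q^d$ in \eqref{E:reg} is $\sum_l(xl)^pS_{\nu+l\alpha^\vee,\,d-jlc}$. The energy of the $l$-th term, minus the energy of $S_{\nu,d}$, equals $-|c|\,l(l+b)/k$. So only the $|b|+1$ values of $l$ between $0$ and $-b$ occur. Take a polynomial in $l$ of degree $|b|$ which vanishes at all of them except $l=0$. Its product with $x^{|b|}$ is a combination of the $(xl)^p$ with coefficients polynomial in $x$. Therefore $S_{\nu,d}$ has a pole of order at most $|b|$ along the wall.

Since the masses are not rational, the matter factors of $\Pi^k\Gamma_\nu$ have neither zero nor pole along the wall. If $j=0$ the same holds for the root factors. If $j\ge1$, the factors $\sG(1-\alpha(a))^{-k}\,\Gamma(1-\alpha(a))^{\alpha(\nu)}$ give a pole of order exactly $b$ (a zero if $b<0$). So the pole of $t_{\nu,d}$ has order at most $|\alpha(\nu)|$ for $j=0$, and at most $|b|-b$ for $j\ge1$. Both numbers are at most $2Ck$, and the second vanishes for $j\ge C$. As $t_{\nu,d}\in\cO'$ has no other poles, $\Delta t_{\nu,d}$ is a polynomial.
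\end{proof}

\section{Coordinates at weak coupling: proof of Theorem \ref{T:alg}}\label{S:coord}

\subsection{Rescaling}
Fix $v\in\ft_\RR$ on which no non-zero element of the weight lattice vanishes. Introduce a new constant $\hbar$ and put $\sa=\hbar a$, $\sq_i=\hbar^{\beta_i}q_i$. Let $\cO_v$ be the ring of rational functions of $(\sa,\hbar)$ which are regular at $(v,0)$. Let
$$\cB=\cO_v[\Lambda][[\sq]],$$
with monomials $\tilde y^\nu\sq^d$. Then $\hbar^k\cG_k\subset\cB$, and the derivations $\hbar\pa_i$ preserve $\cB$ and the powers of the ideal $(\sq)$. Let $\cE\subset\cB$ be the subring of elements algebraic over $\cH(\hbar)$. It is stable under the $\hbar\pa_i$.

By a \emph{substitution} we mean a continuous automorphism of $\cB$ which fixes $\hbar$ and $\sq$ and is the identity modulo $(\sq)$. It is given by the images of $\sa$ and $\tilde y$.

\begin{Lem}\label{L:coord}
There is a substitution $\phi$ such that the coordinates of $A=\phi(\sa)$ and the elements $Y^\nu=\phi(\tilde y^\nu)$ lie in $\cE$.
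\end{Lem}

\begin{proof}
Fix $i$, and let $\alpha$ run over the long roots of $G_i$; say there are $M$ of them. Their coroots are the elements $\nu\in\Lambda$ with $q^{Q(\nu)}=q_i$. Put
$$f_j=\pa_i^{j+1}(\pa_i-1)H_i\in\cH,\qquad j\ge0.$$
By Lemma~\ref{L:growth}, $f_j\in\cG_{j+3}$. By \eqref{E:hat}, $f_j$ is divisible by $q_i$. Since $\pa_i$ multiplies $q_i\hat y^{\alpha^\vee}$ by $1+\alpha(a)$, the same formula gives
$$\hbar^{j+3}\sq_i^{-1}f_j\equiv\sum_\alpha(\hbar+\alpha(\sa))^j\,c_\alpha\,\tilde y^{\alpha^\vee}\pmod{\sq},$$
where $c_\alpha=\hbar^{3-\beta_i}\alpha(a)(1+\alpha(a))^2\ell_{\alpha^\vee}(a)$ is a unit of $\cO_v$. Consider the system
$$\sum_\alpha L_\alpha^j\,C_\alpha=\hbar^{j+3}\sq_i^{-1}f_j,\qquad0\le j<2M,$$
in the unknowns $L_\alpha,C_\alpha$. We have just written down a solution modulo $(\sq)$. The Jacobian of the system is $\pm\prod C_\alpha\prod_{\{\alpha,\alpha'\}}(L_\alpha-L_{\alpha'})^4$, and it is a unit at that solution. By Hensel's lemma the solution lifts to $\cB$. Being non-degenerate, the lift is algebraic over $\cH(\hbar)$.

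Now let $\alpha$ run over a base of the system of long roots. The corresponding coroots form a basis of the coroot lattice of $G_i$. Define the $i$-th components of $A$ and $Y$ by $\hbar+\alpha(A)=L_\alpha$ and $Y^{\alpha^\vee}=C_\alpha/c_\alpha(A,\hbar)$.
\end{proof}

\subsection{Proof of Theorem \ref{T:alg}}
The Jacobian of $(A,Y)$ with respect to $(\sa,\tilde y)$ is $1$ modulo $(\sq)$. Since $A$ and $Y$ are algebraic over $\cH(\hbar)$, the differentials of elements of $\cH$ with respect to $(a,y)$ span a space of dimension $2r$. In particular $\cH$ has transcendence degree at least $2r$ over $K$.

Let $\cP\supset\cH$ be the fraction field of $\cA$. Suppose that $f_1,\dots,f_n\in\cA_{k_0}$ are algebraically independent over $B$, and that $g_1,\dots,g_m\in\cA_{k_1}$ are linearly independent over $B[f_1,\dots,f_n]$. Then $\cA_{kk_0+k_1}$ has rank at least $m\binom{k+n}n$ for every $k$. By Proposition~\ref{P:rank}, $n\le2r+s'$. Moreover, if $n=2r+s'$ then $m$ is bounded in terms of $k_0$.

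The field $K$ has transcendence degree $s'$ over $B$. Hence $\cP$ is finitely generated of transcendence degree $2r$ over $K$. So is its subfield $\cH$, and $\cP$ is finite over $\cH$. The statement on differentials gives the non-vanishing of the Jacobian and the non-degeneracy of the bracket. The rest of (2) and (3) holds by the definition of $\cA$. \qed

\section{Convergence: proof of Theorem \ref{T:an}}\label{S:conv}

In this section all $\beta_i\ge1$. We write $\pa=\sum\pa_i$ and $H=\sum H_i$, identify $\ft^*$ with $\ft$ by $(\cdot,\cdot)$, and denote the corresponding norm by $\|\cdot\|$.

\subsection{The equations near the weak coupling point}
Let $\cB^{\rm alg}\subset\cB$ consist of the elements algebraic over $\CC(\sa,\tilde y,\hbar,\sq)$. By Theorem~\ref{T:alg}, the elements $A,Y,\hbar,\sq$ form a transcendence basis of the algebraic closure of $\cH(\hbar)$. Hence
\begin{equation}\label{E:alg}
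\cE=\phi(\cB^{\rm alg}).
\end{equation}
Truncating $\phi^{-1}$ modulo $(\sq)^3$ on generators gives a substitution $\phi'$ defined by rational functions. Replacing $\phi$ by $\phi\phi'$, we may assume that $\phi$ is the identity modulo $(\sq)^3$.

\begin{Lem}\label{L:eis}
Let $U=\sum U_{\nu,d}\,\tilde y^\nu\sq^d\in\cB^{\rm alg}$. There are a constant $C$ and a polydisc around $(v,0)$ such that $U_{\nu,d}=0$ unless $\|\nu\|\le C(|d|+1)$, and $U_{\nu,d}$ is holomorphic and bounded by $C^{|d|+1}$ on the polydisc.
\end{Lem}

\begin{proof}
Let $U_{(j)}$ be the part of $U$ of degree $j$ in $\sq$. By Eisenstein's theorem on algebraic series, there is a polynomial $P_0\neq0$ in all the variables such that $P_0^{j+1}U_{(j)}$ is a polynomial of degree $O(j+1)$. Comparing Newton polytopes gives the first assertion.

An algebraic formal power series is convergent. Apply this to the expansion of $U$ at each point of the compact torus $(\sa,\hbar,\sq)=(v,0,0)$, $|\tilde y|=1$. We find that $U$ is holomorphic near this torus, and Cauchy's inequalities give the second assertion.
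\end{proof}

\begin{Prop}\label{P:weak}
There is a compact set $\Xi\subset\ft_\RR$, with non-empty interior and mapping onto $\ft_\RR/\Lambda$, with the following property. For every $\rho\ge1$ and all sufficiently large $R$, the sum
$$\sum_{\nu,d}|\ell_\nu(a)\,Z_d(a+\nu)|\,\rho^{|Q(\nu)|+|d|}$$
is bounded on $\Xi+\sqrt{-1}Rv$.
\end{Prop}

\begin{proof}
Let $\omega(\sa)$ be the truncation modulo $(\sq)^3$ of $\hbar\nabla F$, the gradient being taken in $a$. By \eqref{E:deg} it is a polynomial in $\sq$ without constant term, with coefficients in $\cO_v\otimes\ft$. Modulo $(\sq)^3$ we have $\hbar\pa A\equiv0$ and $\hbar\pa\log Y\equiv\sa+\pa\omega$. So by \eqref{E:alg} there are $U_1,U_2,h$, with components in $\cB^{\rm alg}$, such that
$$\hbar\pa A=U_1(A,Y),\qquad\hbar\pa\log Y=A+(\pa\omega)(A)+U_2(A,Y),\qquad\hbar^2H=h(A,Y).$$
Here $U_1,U_2\equiv0$ modulo $(\sq)^3$, and $h\equiv\frac12(\sa,\sa)$ modulo $(\sq)$.

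Write $A=\sa+X_1$ and $Y=\hat y\exp(\omega(\sa)/\hbar+X_2)$. Then $X_1,X_2$ are series in $\hat y,q$ which vanish at $q=0$, and
\begin{equation}\label{E:fix}
\begin{aligned}
\hbar\pa X_1&=U_1(A,Y),\\
\hbar\pa X_2&=X_1+(\pa\omega)(A)-(\pa\omega)(\sa)+U_2(A,Y).
\end{aligned}
\end{equation}
The operator $\pa$ multiplies $\hat y^\nu q^d$ by $|d|+(a,\nu)$, so these equations determine $X_1,X_2$ order by order in $q$. By Lemma~\ref{L:eis} there is $C_1$ such that $U_1,U_2,h$ are supported in the cone $\|\nu\|\le C_1|d|$. By induction, so are $X_1$ and $X_2$.

The line $\RR v$ is dense in $\ft_\RR/\Lambda$. Hence for some $b_0$ the set
$$\Xi=\{\xi+bv:\ \xi\in\ft_\RR,\ \|\xi\|\le1/2C_1,\ |b|\le b_0\}$$
maps onto $\ft_\RR/\Lambda$. Let $a=\xi+(b+\sqrt{-1}R)v$ with $R\ge b_0$. For $(\nu,d)$ in the cone, $|d|+(\xi,\nu)$ is real and at least $|d|/2$. Its distance from the line $\RR(b+\sqrt{-1}R)$ is therefore at least $|d|/4$. So
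\begin{equation}\label{E:div}
\bigl||d|+(a,\nu)\bigr|\ge|d|/4.
\end{equation}

Now put $\hbar=1/(\sqrt{-1}R)$, so that $\sa=v+O(R^{-1})$. Work in the Banach algebra of series $\sum c_{\nu,d}\,\hat y^\nu q^d$ with norm $\sum|c_{\nu,d}|\rho^{|d|}$. The constants below may depend on $\rho$, but not on $R$, $\xi$ or $b$. By \eqref{E:div}, $\pa^{-1}$ has norm at most $4$ on the series supported in the cone and vanishing at $q=0$.

Since $\beta_i\ge1$, the elements $\sq_i$ have norm $O(R^{-1})$, and $\omega/\hbar$ has norm $O(1)$. Consider the unit ball of pairs $(X_1,X_2)$ of such series, for the norm $\max(R^{3/2}\|X_1\|,\|X_2\|)$. On this ball $Y^\nu$ has norm $e^{O(\|\nu\|)}$. So by Lemma~\ref{L:eis}, for large $R$ the maps $U_1(A,Y)$ and $U_2(A,Y)$ have norm and Lipschitz constant $O(R^{-3})$, and $h(A,Y)$ is bounded.

Apply $(\hbar\pa)^{-1}$ to the right sides of \eqref{E:fix}. In the chosen norm the resulting map has size and Lipschitz constant $O(R^{-1/2})$. For large $R$ it is therefore a contraction of the ball, and its fixed point is the formal solution. Hence $H$ has norm $O(R^2)$. The same follows for
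$$\log(\Theta/\Pi)=\pa^{-1}\bigl(H-\tfrac12(a,a)\bigr).$$
So the norm of $\Theta/\Pi$ is bounded on $\Xi+\sqrt{-1}Rv$. By \eqref{E:hat} this is the assertion.
\end{proof}

\subsection{Proof of Theorem \ref{T:an}(1)}
Put $M=2+|Q(\nu)|+|d|$. We shall prove that for every $\rho\ge1$
\begin{equation}\label{E:final}
|\Phi_d(a+\nu)|\le C(\rho/2)^{-M},
\end{equation}
uniformly for $a$ in any given compact set disjoint from the walls. This gives the convergence of $\tau$. It also shows that $Z$ is entire where $\Pi(a)\ne0$, and the maximum principle removes this restriction.

We first need a crude bound. By (Z1) and \eqref{E:deg}, $Z_d$ is a polynomial of degree $O(|d|^{3/2})$ divided by $O(|d|^{3/2})$ factors $m-n-\alpha(a)$ with $mn\le|d|$. By Proposition~\ref{P:weak}, the $Z_d$ are uniformly bounded on a translate of a real cube. A polynomial of degree $n$ bounded by $1$ on that cube is bounded by $(C+C\|a\|)^n$ everywhere (Bernstein's inequality). Also $\log|\Pi(a+\nu)|\le O(M\log M)$, by the growth of $\sG$. Hence, locally uniformly off the walls,
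\begin{equation}\label{E:crude}
\log|\Phi_d(a+\nu)|\le O(M^{3/2}\log M).
\end{equation}

Put $\Omega(a)=\prod_\alpha\sin\pi\alpha(a)$ and $E=Q(a+\nu)+d\in\CC^s$. For $\delta>0$, $u\in\ft$ and $t\in\CC^s$ set
$$\tau_\delta(a)=\sum_{\nu,d}\Phi_d(a+\nu)\exp\Bigl(\Omega(a)\,(u,a+\nu)+t\cdot E-\delta\bigl(\textstyle\sum_iE_i\bigr)^2\Bigr).$$
Since $\sum E_i=M+O(M^{1/2})$, this series converges locally uniformly off the walls by \eqref{E:crude}. Its sum is $\Lambda$-periodic.

We claim that $\tau_\delta$ is entire in $a$. Near a generic point of a wall $x=\alpha(a)-j=0$, group together the terms $(\nu+l\alpha^\vee,d)$ with a given value of $d+Q(\nu+l\alpha^\vee)+jlc$. Each group is finite. Within a group, $E-xlc$ is independent of $l$, and $\Omega$ is divisible by $x$. So the exponential factor is a holomorphic function of $a$ and $xl$. Since $\Theta$ is regular, the sum over each group has no pole. The series converges uniformly on small circles around the wall, so $\tau_\delta$ is holomorphic there. Hartogs' theorem takes care of the intersections of walls.

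Choose $R$ so large that Proposition~\ref{P:weak} applies, and that the convex hull of $W\cdot Rv$ contains the imaginary parts of the given compact set. Let $\operatorname{Re}t_i=\log(\rho/2)$ and $|\operatorname{Im}t_i|\le\pi$, and let $u$ lie in a fixed ball. On $\Xi+\sqrt{-1}Rv$ we have $|\Pi\Gamma_\nu|\le Ce^{C\|\nu\|}$. So there the terms of $\tau_\delta$ are bounded by $Ce^{C\|\nu\|}2^{-M}$, uniformly in $0<\delta\le1$. By periodicity and $W$-symmetry, $\tau_\delta$ is bounded independently of $\delta$ when $\operatorname{Im}a\in W\cdot Rv$.

For an entire $\Lambda$-periodic function, the logarithm of the maximum modulus at fixed $\operatorname{Im}a$ is a convex function of $\operatorname{Im}a$. Hence the same bound holds on the given compact set, where $\Omega(a)\ne0$. There the function $\tau_\delta\exp(-\Omega(a)(u,a)-t\cdot Q(a))$ is a Fourier series
$$\sum_{\nu,d}\Phi_d(a+\nu)\,e^{-\delta(\sum E_i)^2}\,e^{(\eta',\nu)}\,e^{t\cdot(Q(\nu)+d)}$$
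in independent variables $t$ and $\eta'$, defined by $(\eta',\nu)=\Omega(a)(u,\nu)+\sum t_i(a,\nu)_i$. If the ball for $u$ is large, $\eta'$ covers a full set of imaginary periods. Cauchy's inequalities then bound each coefficient by $C(\rho/2)^{-M}$. Letting $\delta\to0$ gives \eqref{E:final}. \qed

\subsection{Proof of Theorem \ref{T:an}(2)}
We have $\pa_iH_j=\pa_jH_i$. So for $z\in\cX$ there is a unique series $\tau_z(t)=\sum_I\tau_I(z)t^I$ with $\tau_z(0)=1$ and
$$\frac{\pa}{\pa t_i}\log\tau_z=H_i\bigl(e^{\sum t_j\pa_j}z\bigr).$$
The $\tau_I$ are regular functions on $\cX$. By the local existence theorem for holomorphic flows, the plurisubharmonic functions $|I|^{-1}\log|\tau_I|$ are locally uniformly bounded above.

By \eqref{E:final}, the series \eqref{E:tau} defines a meromorphic map from the space of $(a,\eta,\log q)$ to $\cX$. By Theorem~\ref{T:alg}(1) it is generically a local isomorphism. So $\tau_z$ is entire for $z$ in a non-empty open set, and on that set $|I|^{-1}\log|\tau_I|\to-\infty$.

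A sequence of plurisubharmonic functions on a connected manifold, locally uniformly bounded above, either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$ \cite[Theorem 3.2.12]{Ho}. The second case would give a subsequence with a finite limit almost everywhere, which is excluded. Hence $\tau_z$ is entire for every $z\in\cX$. \qed

\subsection{Proof of Corollary \ref{C:simple}}
If $\pa^nH$ is algebraic over $K(H,\dots,\pa^{n-1}H)$, then so are all higher derivatives. By Theorem~\ref{T:alg}(1), the least such $n$ is $2r$. This gives $P$. If $\beta>0$, normalize $P$ to be irreducible in $\CC[q,h_0,\dots,h_{2r}]$, and apply Theorem~\ref{T:an}(2) to $\cX=\{P=0,\ q\,\pa P/\pa h_{2r}\ne0\}$. \qed

\section{Relation to the AGT conjecture}\label{S:AGT}

\subsection{Other definitions of the partition function}
Sections~\ref{S:theta}--\ref{S:conv} apply to every series with constant term $1$ satisfying (Z1)--(Z3). These properties determine the series up to the usual ambiguities.

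\begin{Prop}\label{P:unique}
Any two such series $Z,Z'$ are related by
$$Z'(q)=\exp\Bigl(\frac{g_0-\sum_ig_iQ_i(a)}{\eps_1\eps_2}\Bigr)\,Z(q_1e^{g_1},\dots,q_se^{g_s}).$$
Here $g_1,\dots,g_s\in B$ have no constant term, and $g_0=\sum_{d\ne0}q^dg_{0,d}$, where $g_{0,d}$ is a homogeneous polynomial of degree $2-\beta\cdot d$ in $\mu,\eps_1,\eps_2$. In the asymptotically free case, $Z'/Z$ is the exponential of a polynomial in $q$ which does not depend on $a$.
\end{Prop}

\begin{proof}
These transformations form a group. They preserve (Z1)--(Z3), because $Q(a)-Q(\hat a)=mn\eps_1\eps_2Q(\alpha^\vee)$ on $p_\kappa=0$. Suppose that $Z$ and $Z'$ agree in all degrees below $|d|$. Then $Z'_d-Z_d$ is the coefficient of $q^d$ in $\log Z'-\log Z$. By (Z3) it has no pole along any $p_\kappa$. By (Z1) and (Z2), $\eps_1\eps_2(Z'_d-Z_d)$ is a $W$-invariant homogeneous polynomial of degree $2-\beta\cdot d$. It is thus a polynomial in $\mu,\eps_1,\eps_2$, plus a linear combination of the $Q_i(a)$ if $\beta\cdot d=0$. One of the transformations removes it, and we conclude by induction.
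\end{proof}

For $SL(n)$ with fundamental or adjoint matter, the residue formula for Nekrasov's sums over partitions is proved in \cite{SB}, with other conventions for signs and masses. The regularity of $\eps_1\eps_2\log Z$ for these sums is part of Nekrasov's conjecture; see \cite{NO,NY}.

\subsection{Whittaker vectors}
The following remarks are not used in the proofs. For $N=0$, formula \eqref{E:J} is the description of the Nekrasov function as an equivariant $J$-function given in \cite{B}: contracting the bubbles maps $\cM^d$ birationally to the Uhlenbeck space. For simply laced $G$, the form of the AGT conjecture stated in \cite[Section 6]{BFFR} and proved in \cite{BFN} identifies this function with the norm of a Whittaker vector of the $W$-algebra of $\fg$. The condition $\eps_1=-\eps_2$ means that the central charge equals $r$.

For $G=SL(2)$ and $N=0$ put $x=\alpha(a)$. Then
$$H=\frac{x^2}4+\frac q{x^2}\Bigl(2-\frac{\hat y^{\alpha^\vee}}{1+x}-\frac{\hat y^{-\alpha^\vee}}{1-x}\Bigr)+O(q^2),$$
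and by \cite{GIL2,BS} equation \eqref{E:ode} is the most degenerate third Painlev\'e equation,
$$(\pa^2H-\pa H)^2=4(\pa H)^2(H-\pa H)-4q\,\pa H.$$

For any asymptotically free theory, the injective map $\pi$ of Proposition~\ref{P:rank} involves only the orders $d$ with $\beta\cdot d\le k+\deg\Delta$. So any proposed polynomial identity between $q$, the $H_i$ and their derivatives can be proved by checking an explicit finite number of instanton coefficients. In particular, $P$ can be found by a finite computation.

\end{document}
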